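\documentclass[12pt]{amsart}
\usepackage[top=3.2cm,bottom=3.8cm,left=3cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\V}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\HK}{\mathcal{H}^m_K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wf}{\widehat f}

\begin{document}
\begin{center}
{\large\bf An affirmative answer to Busemann's minimality problem\\ for most flats of small codimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 15pt

\begin{center}
\begin{minipage}{14cm}
{\bf Abstract:}
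Busemann asked whether flat $m$-dimensional discs minimize Hausdorff measure in an $n$-dimensional normed space. The answer is known to be affirmative for $m=1$, $2$ and $n-1$. We prove that for every norm in isotropic position and every $m\ge n-n^c$, with $n$ large, it is affirmative for all $m$-flats outside a set of measure $e^{-n^c}$. In fact, each of these flats is the range of a linear projection that does not increase $m$-dimensional Hausdorff measure. No smoothness or strict convexity is assumed. We also prove that every flat of codimension two is minimizing up to the factor $9/8$.
\end{minipage}
\end{center}

\vskip 20pt
\section{\bf Introduction}
\vskip 10pt

Let $K$ be an origin-symmetric convex body in $\Rn$, and let $\|\cdot\|_K$ be the norm with unit ball $K$. We use $\V_m$ for Lebesgue measure in dimension $m$, and $\omega_m$ for the volume of the Euclidean unit $m$-ball. The Grassmannian $G(n,m)$ always carries its Haar probability measure. By \cite{Bu47,Ki}, the Hausdorff measure of an $m$-rectifiable set $S$ in the metric of $\|\cdot\|_K$ is
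\begin{equation}\label{area}
\HK(S)=\int_S\frac{\omega_m}{\V_m(K\cap T_xS)}\dd x ,
\end{equation}
where $\dd x$ is Euclidean area. Thus questions about area in normed spaces are questions about central sections of convex bodies. This is the origin of the list of problems of Busemann and Petty \cite{BP}.

The first problem of the list asks whether smaller hyperplane sections force a smaller volume; see \cite{GKS}. Its version for $m$-dimensional sections has a negative answer for $m\ge4$ \cite{BZ}, and Lin, Liu and Xiong \cite{LLX} recently gave an affirmative answer for $m=2,3$. We study the other basic question about the function $E\mapsto\V_m(K\cap E)$, \emph{Busemann's minimality problem} (\cite[Problem 10]{BP}, \cite[p.~37]{BS}, \cite[Problem 7.7.1]{Th}).

\vskip 3pt
$\mathbf{(BM).}$ Let $\Omega$ be an $m$-dimensional disc in a subspace $E\in G(n,m)$, and let $S$ be a compact Lipschitz surface with the same boundary. Must
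\[
\HK(\Omega)\le\HK(S)\,?
\]

The case $m=1$ is the triangle inequality, and Busemann \cite{Bu49} settled the case $m=n-1$ in 1949. In both cases there is a linear projection $\pi$ of $\Rn$ onto $E$ which is \emph{area-contracting}, meaning that
\[
\Delta_\pi(E'):=\frac{\V_m(\pi(K\cap E'))}{\V_m(K\cap E)}\le1,\quad\forall\,E'\in G(n,m).
\]
More than sixty years later, Burago and Ivanov \cite{BI} settled the case $m=2$; see also \cite{Be,DV}. Vasilyev \cite{Va} studied codimension two in complex normed spaces. He also showed that some planes in four-dimensional normed spaces admit no area-contracting projection. To our knowledge, for $3\le m\le n-2$ it was not known that every norm has a set of minimizing flats of positive measure. The survey \cite{AT} gives more background.

Our main result shows that, in codimension up to a power of $n$, almost all flats are minimizing. Call $K$ \emph{isotropic} if the covariance matrix of the uniform distribution on $K$ is a multiple of the identity. Every $K$ has an isotropic linear image, so this condition serves only to fix the measure on the Grassmannian.

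\begin{thm}\label{main}
There are universal constants $c>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $K$ be an origin-symmetric isotropic convex body in $\Rn$, and let $H$ be a random subspace of codimension $\lfloor n^c\rfloor$. With probability at least $1-e^{-n^c}$, every subspace $E\supset H$ is the range of a linear projection $\pi$ such that, with $m=\dim E$,
\[
\V_m(\pi(K\cap E'))<\V_m(K\cap E),\quad\forall\,E'\in G(n,m)\setminus\{E\}.
\]
\end{thm}

Consequently, if $m\ge n-n^c$, then (BM) has an affirmative answer for all $E\in G(n,m)$ outside a set of measure $e^{-n^c}$. The inequality holds exactly, the competitor $S$ need not be orientable, and equality forces almost all tangent planes of $S$ to be parallel to $E$. An exceptional set is unavoidable in Theorem \ref{main} (Remark 2). In codimension two we control the exceptional flats as well.

\begin{thm}\label{two}
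Let $K$ be an origin-symmetric convex body in $\Rn$, $n\ge4$, and let $m=2$ or $m=n-2$. Every $E\in G(n,m)$ is the range of a linear projection $\pi$ with $\Delta_\pi\le9/8$. In particular, $\HK(\Omega)\le\frac98\HK(S)$ in {\rm(BM)}.
\end{thm}

These results fall short of a complete solution of (BM). They do not decide it for the exceptional flats or in codimension above $n^c$. Our proof gives $c=10^{-6}$, which we have not tried to optimize.

Let us describe the proof of Theorem \ref{main}. Let $X$ be uniform on $K$, scaled to have identity covariance, and let $f$ be its density. Volumes of sections of codimension $k$ are values at the origin of $k$-dimensional marginal densities of $X$. The central limit theorem for convex bodies \cite{K07,EK} describes \emph{typical} marginals. That is not enough here, for two reasons. The competitor $E'$ is arbitrary and is chosen after $E$. Moreover, no error term can be tolerated as $E'\to E$.

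First, we prove that a typical marginal is almost independent of \emph{every} orthogonal direction (Theorem \ref{indep}):
\[
\wf(\eta+a)=e^{-|\eta|^2/2}\big(\wf(a)+o(1)\big),\quad \eta\in H^\perp,\enspace a\perp\eta,
\]
in a polynomial range of frequencies. Approximate independence from one direction fixed in advance is a familiar phenomenon; compare \cite{HL}. The uniformity in $a$ is the main point. If it failed, averaging the offending plane waves would give a function that is large at a sum of independent copies of $X$ but small at a Gaussian vector. An entropy estimate rules this out.

Second, we show that the large values of $\wf$ at high frequencies stay far from $H^\perp$ (Lemma \ref{decay}). This gives the section function a second-order Taylor expansion at $E$ with a controlled cubic remainder, even when $K$ is a polytope (Theorem \ref{expansion}).

Finally, we choose the kernel of $\pi$ so as to cancel the linear term of this expansion. The quadratic term handles the subspaces close to $E$, and independence handles the others.

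Section \ref{s2} gathers the known results that we use. Theorems \ref{main} and \ref{two} are proved in Sections \ref{s3} and \ref{s4}, respectively.

\vskip 20pt
\section{\bf Preliminaries}\label{s2}
\vskip 5pt

From now on, $c$ and $C$ denote positive universal constants whose values may change, and $O(\cdot)$ hides only universal constants. For a matrix $B$, the Hilbert--Schmidt norm is $|B|$ and the operator norm is $\|B\|$. The letter $G$ denotes a standard Gaussian vector of the appropriate dimension, independent of everything else. The inner product is extended bilinearly to $\mathbb C^n$.

\subsection{Area-contracting projections}
\
\vskip 5pt

In (BM), $S$ is the image of a compact $m$-manifold under a Lipschitz map which sends the boundary homeomorphically onto $\partial\Omega$. If $\pi$ is a linear projection onto $E$, then $\pi(S)\supset\Omega$ by degree theory modulo $2$. The area formula and \eqref{area} give
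\begin{equation}\label{compare}
\HK(\Omega)\le\int_S\Delta_\pi(T_xS)\dd\HK(x).
\end{equation}
This justifies the consequences for (BM) stated in the Introduction.

Let $X$ be uniform on $K$. For a $k\times n$ matrix $V$ of rank $k$, let $Z(V)$ be the value at the origin of the density of $VX$. Clearly $Z(AV)=Z(V)/|\det A|$ for $A\in{\rm GL}(k)$.

\begin{lem}\label{jacobian}
Let $U,V$ be $k\times n$ matrices of rank $k$, and let $M$ be an $n\times k$ matrix with $UM=I$. Then $\pi=I-MU$ is a projection onto $\ker U$, and
\[
\Delta_\pi(\ker V)=|\det(VM)|\,\frac{Z(V)}{Z(U)}.
\]
\end{lem}

\begin{proof}
The first assertion is immediate. If $VM$ is singular, then $\ker V$ meets $\ker\pi$ nontrivially and both sides vanish. Otherwise we may assume that $VM=I$. Write $x=y+Mt$ with $y\in\ker U$ and $t\in\mathbb R^k$, so that $Vx=Vy+t$. Up to a factor independent of $V$, the number $Z(V)$ is the volume of
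\[
\{y\in\ker U: y-MVy\in K\}=\pi(K\cap\ker V).
\]
Dividing by the same identity for $V=U$ completes the proof.
\end{proof}

\subsection{Log-concave vectors and several known estimates}
\
\vskip 5pt

A symmetric random vector is \emph{isotropic} if its covariance matrix is $I$. By Pr\'ekopa's theorem, log-concavity passes to marginals and to sums of independent vectors; see \cite{BGVV}.

\begin{thm}\label{known}
Let $Y$ be an isotropic vector in $\mathbb R^l$ with an even log-concave density $p$.
\begin{itemize}
\item[$(1).$] {\rm(Borell; see \cite{BGVV})} $\Ex|\ip vY|^j\le C^jj!$ for unit vectors $v$ and $j\ge1$, and $\Ex|BY|^4\le C|B|^4$ for matrices $B$.
\item[$(2).$] {\rm(\cite[Theorem 5.14]{LV})} $(1-Cl|y|)\,p(0)\le p(y)\le p(0)$ for all $y$.
\item[$(3).$] {\rm(\cite{Pa})} $\Pb(|Y|>C_0\sqrt l)\le e^{-\sqrt l}$ for a universal constant $C_0$.
\item[$(4).$] {\rm(\cite{KL})} $p(0)\le C^l$.
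\item[$(5).$] {\rm(\cite[Theorem 1.1]{BM})} $\Pb(|\log p(Y)-\Ex\log p(Y)|\ge t\sqrt l)\le2e^{-ct}$ for $t>0$.
\item[$(6).$] {\rm(\cite{K23})} If $l\ge2$, the Poincar\'e constant of $Y$ is at most $C\log l$. Hence, by \cite{GM},
\[
\Pb(|Y|\ge\sqrt l+t)\le Ce^{-ct/\sqrt{\log l}},\quad t>0.
\]
Also, by \cite[Theorem 4.1]{CFP}, a sum $S$ of $q$ independent copies of $Y$ can be coupled with a standard Gaussian vector $G'$ so that $\Ex|S-\sqrt q\,G'|^2\le Cl\log l$.
\end{itemize}
\end{thm}

If $X$ is isotropic with an even log-concave density $f$, then $\wf(\zeta)=\Ex e^{i\ip\zeta X}$ is real, even and smooth. Where $\wf$ is small, so are its derivatives.

\begin{lem}\label{markov}
Let $|v|=1$ and $0<\varepsilon\le1$. If $|\wf(\zeta+tv)|\le\varepsilon$ for $|t|\le1$, then
\[
|\partial_v^j\wf(\zeta)|\le C\varepsilon\log^6(e/\varepsilon),\quad 0\le j\le3.
\]
\end{lem}

\begin{proof}
Let $L=3+\lceil\log_2(1/\varepsilon)\rceil$. By Theorem \ref{known} (1), the Taylor polynomial of degree $L$ of $t\mapsto\wf(\zeta+tv)$ has error at most $2^{-L}$ on $[-c,c]$. It is therefore bounded by $2\varepsilon$ on this interval. Markov's inequality for polynomials bounds its first three derivatives by $C\varepsilon L^6$.
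\end{proof}

The following two classical results are needed only in Section \ref{s4}.

\begin{thm}\label{ballfavard}
$(1).$ {\rm(\cite{Ba})} If $g$ is positive, even, integrable and log-concave, then the function $x\mapsto(2\int_0^\infty g(rx)r\dd r)^{-1/2}$ is a norm.

$(2).$ {\rm(\cite{Fa})} If $u\ge0$ is concave on $[0,1]$ with mean $\bar u>0$, and $\Phi$ is convex on $[0,2\bar u]$, then $\int_0^1\Phi(u(s))\dd s\le\frac1{2\bar u}\int_0^{2\bar u}\Phi(s)\dd s$.
\end{thm}

\vskip 20pt
\section{\bf Proof of Theorem \ref{main}}\label{s3}
\vskip 10pt

Dilate $K$ so that the uniform vector $X$ on $K$ is isotropic, and let $f$ be its density. Put
\[
R=n^{1/1000},\qquad d=\lfloor R^{1/1000}\rfloor,\qquad \kappa=R^4/n .
\]
Let $F=H^\perp$ be uniformly distributed in $G(n,d)$. We assume throughout that $n$ exceeds a sufficiently large universal constant.

Call a random triple $(\theta,a,z)\in\mathbb S^{n-1}\times\Rn\times\mathbb C$ \emph{admissible} if almost surely
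\begin{equation}\label{constraints}
a\perp\theta,\qquad |a|\le R,\qquad |z|\le R,
\end{equation}
and if both $\lambda=\operatorname{Re}z$ and $\lambda=\operatorname{Im}z$ satisfy
\begin{equation}\label{subg}
\Ex e^{\lambda\ip\theta x}\le e^{\kappa|x|^2},\quad\forall\,x\in\Rn .
\end{equation}
Beyond \eqref{constraints}, nothing is assumed about the distribution of $a$.

\begin{lem}\label{moment}
Let $(\theta,a,z)$ be admissible, let $\omega$ be a complex random variable with $|\omega|\le1$, and let $\tau>0$. Define
\begin{equation}\label{phi}
\varphi(x)=\Ex\big[\omega\exp\big(\tau z^2/2+i\ip{z\theta+a}x\big)\big],\quad x\in\Rn .
\end{equation}
If $N$ is a positive even integer and $\tau N\le2nR^{-9}$, then $\Ex|\varphi(\sqrt\tau G)|^N\le e^{\tau N}$.
\end{lem}

\begin{proof}
The function $\overline\varphi$ also has the form \eqref{phi}, with the admissible triple $(\theta,-a,-\bar z)$. Write $|\varphi|^N$ as an expectation over $N$ independent admissible triples $(\theta_j,a_j,z_j)$. Put $u_j=(\operatorname{Re}z_j)\theta_j$ and $v_j=(\operatorname{Im}z_j)\theta_j$. Integrating over $G$ and taking absolute values gives $\Ex|\varphi(\sqrt\tau G)|^N\le\Ex e^{\tau\Xi/2}$, where
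\begin{align*}
\Xi&=\sum_j(|u_j|^2-|v_j|^2)-\Big|\sum_j(u_j+a_j)\Big|^2+\Big|\sum_jv_j\Big|^2\\
&=\sum_{i\ne j}\big(\ip{v_i}{v_j}-\ip{u_i+2a_i}{u_j}\big)-\Big|\sum_ja_j\Big|^2 .
\end{align*}
The second equality uses $a_j\perp u_j$.

We decouple, as in the proof of the Hanson--Wright inequality \cite{RV}. Let $I$ be a uniformly random subset of $\{1,\dots,N\}$, with complement $J$, and write $a_I=\sum_{i\in I}a_i$, and so on. Since $|\sum_ja_j|^2=4\Ex_I|a_I|^2-\sum_j|a_j|^2$, we have
\[
-\Big|\sum_ja_j\Big|^2\le-R^{-2}\Big|\sum_ja_j\Big|^2\le N-4R^{-2}\Ex_I|a_I|^2 .
\]
Hence $\Xi\le N+4\Ex_I\Xi_I$, where
\[
\Xi_I=\ip{v_I}{v_J}-\ip{u_I+2a_I}{u_J}-R^{-2}|a_I|^2 .
\]
By Jensen's inequality, it remains to prove that $\Ex e^{2\tau\Xi_I}\le e^{\tau N/2}$ for each fixed $I$.

Condition on the triples indexed by $I$. By the Cauchy--Schwarz inequality and \eqref{subg}, each $j\in J$ contributes a factor at most
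\[
\exp\big(8\kappa\tau^2(|v_I|^2+|u_I+2a_I|^2)\big)\le\exp\big(16\kappa\tau^2(|u_I|^2+|v_I|^2)+64\kappa\tau^2|a_I|^2\big).
\]
As $64\kappa\tau^2N\le2\tau R^{-2}$, the last term of $\Xi_I$ absorbs all the terms containing $a_I$. With $\mu=16\kappa\tau^2N$, we obtain
\[
\Ex e^{2\tau\Xi_I}\le\Ex e^{\mu(|u_I|^2+|v_I|^2)}\le\big(\Ex e^{2\mu|u_I|^2}\big)^{1/2}\big(\Ex e^{2\mu|v_I|^2}\big)^{1/2}.
\]
Now $8\mu\kappa N\le512R^{-10}\le1/2$ and $8\mu\kappa Nn\le256R^{-1}\tau N\le\tau N/2$. So \eqref{subg} gives
\[
\Ex e^{2\mu|u_I|^2}=\Ex e^{2\sqrt\mu\ip G{u_I}}\le\Ex e^{4\mu\kappa N|G|^2}=(1-8\mu\kappa N)^{-n/2}\le e^{\tau N/2}.
\]
The same bound holds for $v_I$, and the lemma follows.
\end{proof}

\begin{thm}\label{indep}
With probability at least $1-e^{-R}$, the subspace $F$ has the following property. For all $\eta\in F$ and $a\perp\eta$ with $|\eta|,|a|\le R$,
\begin{equation}\label{G1}
\big|\wf(\eta+a)-e^{-|\eta|^2/2}\wf(a)\big|\le C\,\frac{1+|\eta|}R\,e^{-|\eta|^2/2}.
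\end{equation}
\end{thm}

\begin{proof}
Consider the entire functions
\[
\Psi_{\theta,a}(z)=e^{z^2/2}\,\Ex\big[e^{i\ip{z\theta+a}X}\mathbf 1_{\{|X|\le C_0\sqrt n\}}\big].
\]
Let $\mathcal B\subset G(n,d)$ be the compact set of those $F$ for which $|\Psi_{\theta,a}(z)|\ge e^5$ for some unit vector $\theta\in F$ and some $a,z$ satisfying \eqref{constraints}.

If $F\notin\mathcal B$, the Schwarz lemma gives $|\Psi_{\theta,a}(z)-\Psi_{\theta,a}(0)|\le2e^5|z|/R$. Take $z=|\eta|$ and $\eta=z\theta$. By Theorem \ref{known} (3), removing the indicator changes each expectation by at most $e^{-\sqrt n}\le R^{-1}e^{-R^2/2}$. This yields \eqref{G1}. So we suppose that $\Pb(\mathcal B)>e^{-R}$ and derive a contradiction.

\textbf{Step~1.} Construct an admissible triple.

Choose $F$ uniformly from $\mathcal B$, and select a triple $(\theta,a,z)$ as above in a Borel way. Then multiply $(\theta,a)$ by an independent random sign. This leaves $\Psi:=\Psi_{\theta,a}(z)$ unchanged, because $X$ is symmetric.

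Let $x$ be a unit vector and let $P_F$ be the orthogonal projection onto $F$. Under the Haar measure, the moments of $n|P_Fx|^2$ are at most those of a $\chi^2$ variable with $d$ degrees of freedom. Hence $e^{n|P_Fx|^2/4}$ has mean at most $2^{d/2}$. After conditioning on $\mathcal B$, we get $\Ex e^{n\ip\theta x^2/4}\le e^{2R}$, and so $\Ex e^{n\ip\theta x^2/(8R)}\le e$ by Jensen's inequality. Expanding in power series, we conclude that for every $x\in\Rn$ and $\lambda\in\{\operatorname{Re}z,\operatorname{Im}z\}$,
\[
\Ex e^{\lambda\ip\theta x}\le\Ex\cosh(R\ip\theta x)\le e^{CR^3|x|^2/n}\le e^{\kappa|x|^2}.
\]

\textbf{Step~2.} Construct a function which is large at a sum of copies of $X$.

Let $q=\lfloor R^{20}\rfloor$ and $\tau=q(1+R^{-2})$. Take independent copies $X_1,\dots,X_q$ of $X$, and put
\[
S=X_1+\dots+X_q,\qquad W=S+\sqrt q\,R^{-1}G,\qquad\mathcal T=\{\max_j|X_j|\le C_0\sqrt n\}.
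\]
The vector $W/\sqrt\tau$ is symmetric, isotropic and log-concave. For a fixed triple,
\[
\Ex\big[e^{i\ip{z\theta+a}W}\mathbf 1_{\mathcal T}\big]=e^{-\tau z^2/2}\,\Psi^q\,e^{-q|a|^2/(2R^2)}.
\]
Define $\varphi$ by \eqref{phi} with $\omega=(\overline\Psi/|\Psi|)^q$. Then
\begin{equation}\label{large}
\Ex[\varphi(W)\mathbf 1_{\mathcal T}]\ge e^{9q/2}.
\end{equation}
We also need a crude upper bound. By Jensen's inequality, $|\varphi(x)|^2\le e^{\tau R^2}\Ex e^{-2(\operatorname{Im}z)\ip\theta x}$. Put $x=W$, integrate over $G$, and then use \eqref{subg} together with $|S|\le C_0q\sqrt n$ on $\mathcal T$. This gives
\begin{equation}\label{crude}
\Ex[|\varphi(W)|^2\mathbf 1_{\mathcal T}]\le\exp(\tau R^2+2q+4C_0^2\kappa q^2n)\le\exp(R^{50}).
\end{equation}

\textbf{Step~3.} Show that $W$ rarely lies in $\mathcal A=\{|\varphi|>e^{2\tau}\}$.

Choose an even $N$ with $nR^{-9}\le\tau N\le2nR^{-9}$. By Lemma \ref{moment},
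\begin{equation}\label{gaussA}
\Pb(\sqrt\tau G\in\mathcal A)\le\exp(-nR^{-9}).
\end{equation}
Let $w$ and $\gamma$ be the densities of $W$ and $\sqrt\tau G$, and let $\ell=\log(w/\gamma)$. With the coupling of Theorem \ref{known} (6), $w$ and $\gamma$ are mixtures of Gaussians with covariance $qR^{-2}I$, centered at $S$ and at $\sqrt q\,G'$ respectively. Relative entropy is jointly convex, so
\[
\Ex\,\ell(W)\le\frac{R^2}{2q}\,\Ex|S-\sqrt q\,G'|^2\le nR^{-17}.
\]
Up to an additive constant, $\ell(W)$ is the sum of $\log w(W)$ and $|W|^2/(2\tau)$. If $\ell(W)\ge nR^{-9}/2$, then one of these two terms exceeds its mean by $nR^{-9}/5$. Therefore \eqref{gaussA} and Theorem \ref{known} (5), (6) give
\[
\Pb(W\in\mathcal A)\le\exp(-nR^{-9}/2)+C\exp\Big(-\frac{c\sqrt n}{R^9\sqrt{\log n}}\Big)\le\exp(-R^{400}).
\]
By \eqref{crude} and the Cauchy--Schwarz inequality,
\[
\Ex[|\varphi(W)|\mathbf 1_{\mathcal T}]\le e^{2\tau}+\exp\big((R^{50}-R^{400})/2\big)\le e^{4q}+1 .
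\]
This contradicts \eqref{large}.
\end{proof}

\noindent{\bf Remark 1.} The proof works for every isotropic vector with an even log-concave density. The case $a=0$ of \eqref{G1} is a form of Klartag's central limit theorem \cite{K07}. For general $a$, the factor $\wf(a)$ may be far from Gaussian.

\begin{lem}\label{decay}
With probability at least $1-e^{-n}$, the subspace $F$ has the following property. For all $\eta\in F$ and $a\in\Rn$ with $|\eta|\ge R$ and $|a|\le|\eta|^{9/10}$,
\begin{equation}\label{G2}
|\wf(\eta+a)|\le|\eta|^{-20d}.
\end{equation}
\end{lem}

\begin{proof}
Fix $r\ge R$ and let $\Lambda_r=\{\zeta:|\wf(\zeta)|\ge(2r)^{-20d}\}$.

\textbf{Step~1.} Show that $\Lambda_r$ can be covered by $r^{n/100}$ unit balls.

We use an argument of large sieve type. Let $\zeta_1,\dots,\zeta_L\in\Lambda_r$ have mutual distances at least $1$, and put $\Sigma(x)=\sum_je^{i\ip{\zeta_j}x}$. Choose an even $q$ with $n/(40000d)\le q\le n/(20000d)$, and let $S$ be a sum of $q$ independent copies of $X$. With $\beta=(2r)^{-n/1000}$,
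\[
\Ex\,\Sigma(S)=\sum_j\wf(\zeta_j)^q\ge L\beta .
\]
By Theorem \ref{known} (1), $\Ex e^{c\ip vX}\le2$ for unit vectors $v$. Let $\rho=Cn\log r$ with $C$ large. A $\frac12$-net of the sphere gives $\Pb(|S|>\rho)\le5^n2^qe^{-c\rho/2}\le\beta/2$. Hence
\begin{equation}\label{sieve}
(L\beta/2)^2\le\Ex\big[|\Sigma(S)|^2\mathbf 1_{\{|S|\le\rho\}}\big].
\end{equation}
By Theorem \ref{known} (2), (4), the density of $S$ is at most $(C/\sqrt q)^n$. On the ball of radius $\rho$, this is at most $(C\sqrt d\log r)^n$ times the density of $\rho G/\sqrt n$. A ball of radius $l+1$ contains at most $(2l+3)^n$ of the points $\zeta_j$, so
\[
\Ex\Big|\Sigma\Big(\frac{\rho G}{\sqrt n}\Big)\Big|^2=\sum_{i,j}e^{-\rho^2|\zeta_i-\zeta_j|^2/(2n)}\le L\Big(1+\sum_{l\ge1}(2l+3)^ne^{-\rho^2l^2/(2n)}\Big)\le2L .
\]
Together with \eqref{sieve} and $d\le r^{1/1000}$, this gives $L\le8\beta^{-2}(C\sqrt d\log r)^n\le r^{n/100}$. A maximal family $\{\zeta_j\}$ provides the covering.

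\textbf{Step~2.} Show that $F$ stays away from these balls.

If \eqref{G2} fails for some $\eta$ with $r\le|\eta|\le2r$, then $\eta+a\in\Lambda_r$. So some center $\zeta_j$ satisfies $|\zeta_j|\ge r/2$ and $\operatorname{dist}(\zeta_j,F)\le3r^{9/10}$. Since $d\le n/2$, a fixed unit vector lies within distance $\varepsilon$ of $F$ with probability at most $(C\varepsilon)^{n-d}$. Thus the probability of failure at scale $r$ is at most $r^{n/100}(Cr^{-1/10})^{n/2}$. The sum of these bounds over $r=R,2R,4R,\dots$ is less than $e^{-n}$.
\end{proof}

In the rest of this section, fix $F$ satisfying \eqref{G1} and \eqref{G2}, and put
\[
\delta=R^{-1/12},\qquad Z_k=(2\pi)^{-k/2}.
\]

\begin{thm}\label{expansion}
Let $1\le k\le d$, let $U$ be a $k\times n$ matrix with orthonormal rows in $F$, and let $\mathcal N_U$ be the space of $k\times n$ matrices $B$ with $BU^t=0$. Then
\begin{equation}\label{global}
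\Big|\frac{Z(U+B)}{Z_k}-\Ex e^{-|BX|^2/2}\Big|\le\delta^3,\quad B\in\mathcal N_U,\enspace\|B\|\le1/\delta .
\end{equation}
Moreover, there is a real polynomial $\mathcal P$ on $\mathcal N_U$ of degree at most $2$ such that
\begin{equation}\label{local}
\Big|\frac{Z(U+B)}{Z_k}-\mathcal P(B)\Big|\le Ck^8|B|^3,\quad B\in\mathcal N_U,\enspace|B|\le\delta .
\end{equation}
\end{thm}

\begin{proof}
\textbf{Step~1.} Truncate the Fourier integral.

Let $B\in\mathcal N_U$, $V=U+B$ and $T\ge\delta^{-3}$. The covariance of $VX$ is $I+BB^t\ge I$, so its density $p$ satisfies the inequalities of Theorem \ref{known} (2) with $l=k$. Hence
\[
\big(1+O(k^2/T)\big)Z(V)=\Ex\,p(G/T)=Z_k^2\int_{\mathbb R^k}\wf(V^t\eta)\,e^{-|\eta|^2/(2T^2)}\dd\eta .
\]
The region $|\eta|>T^2$ contributes at most $Z_k(2T)^ke^{-T^2/4}\le Z_k/T$. Let
\[
\chi_T(\eta)=e^{-|\eta|^2/(2T^2)}\mathbf 1_{\{|\eta|\le T^2\}},\qquad
I_T(B)=Z_k\int_{\mathbb R^k}\wf(U^t\eta+B^t\eta)\chi_T(\eta)\dd\eta .
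\]
Then $0\le1-\chi_T(\eta)\le|\eta|^2/T^2$, and
\begin{equation}\label{trunc}
Z(U+B)/Z_k=\big(1+O(k^2/T)\big)\big(I_T(B)+O(1/T)\big).
\end{equation}
Note that $U^t\eta\in F$ has length $|\eta|$, and that $B^t\eta\in\ker U$ is orthogonal to it.

\textbf{Step~2.} Prove \eqref{global}.

Take $T=\delta^{-4}=R^{1/3}$. On the support of $\chi_T$ we have $|\eta|,|B^t\eta|\le R$. So \eqref{G1} gives
\[
I_T(B)=\Ex\big[\wf(B^tG)\chi_T(G)\big]+O(\sqrt k/R)=\Ex e^{-|BX|^2/2}+O(k/T^2).
\]
By \eqref{trunc}, the left side of \eqref{global} is at most $Ck^2\delta^4\le\delta^3$.

\textbf{Step~3.} Prove \eqref{local}.

Let $a\in\ker U$ with $|a|\le1+|\eta|^{5/6}$. By \eqref{G1} and \eqref{G2}, $|\wf(U^t\eta+a)|$ is at most $Ce^{-|\eta|^2/2}$ if $|\eta|\le R$, and at most $|\eta|^{-20d}$ if $|\eta|>R$. Lemma \ref{markov} now shows that for $a,v\in\ker U$ with $|a|\le|\eta|^{5/6}$ and $|v|=1$, and for $0\le j\le3$,
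\begin{equation}\label{deriv}
|\partial_v^j\wf(U^t\eta+a)|\le h(\eta):=
\begin{cases}
C(1+|\eta|)^{12}e^{-|\eta|^2/2},&|\eta|\le R,\\
C|\eta|^{-10d},&|\eta|>R.
\end{cases}
\end{equation}
Since $k\le d$, we have $Z_k\int_{\mathbb R^k}(1+|\eta|)^4h(\eta)\dd\eta\le Ck^8$. Therefore the integral
\[
\mathcal P(B)=Z_k\int_{\mathbb R^k}\Big(\wf(U^t\eta)+\ip{\nabla\wf(U^t\eta)}{B^t\eta}+\frac12\ip{\nabla^2\wf(U^t\eta)B^t\eta}{B^t\eta}\Big)\dd\eta
\]
converges absolutely and defines a polynomial on $\mathcal N_U$.

For $0<|B|\le\delta$, we let the cutoff depend on $B$ and take $T=|B|^{-3}$. On the support of $\chi_T$ we have $|B|\le|\eta|^{-1/6}$, hence $|B^t\eta|\le|\eta|^{5/6}$. Expand the integrand of $I_T(B)$ by Taylor's formula. By \eqref{deriv}, the remainder contributes at most $Ck^8|B|^3$. Removing $\chi_T$ from the other terms costs at most $Ck^8/T^2$. So $I_T(B)=\mathcal P(B)+O(k^8|B|^3)$.

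On the other hand, \eqref{global} and \eqref{trunc} give $Z(U+B)/Z_k=I_T(B)+O(k^2|B|^3)$. This proves \eqref{local} for $B\ne0$, and the case $B=0$ follows by continuity.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}\thinspace\rm:]
The properties \eqref{G1} and \eqref{G2} hold together with probability at least $1-e^{-R}-e^{-n}\ge1-\exp(-n^{10^{-6}})$. Let $E\supset H$ have codimension $k\ge1$. Then $E=\ker U$ with $U$ as in Theorem \ref{expansion}. Below, $o(1)$ denotes quantities bounded by a universal sequence tending to $0$ as $n\to\infty$. For example, $k^9\delta=o(1)$.

By Theorem \ref{known} (1), $\Ex e^{-|BX|^2/2}=1-|B|^2/2+O(|B|^4)$. Since the left side decreases along rays, it follows that
\begin{equation}\label{gain}
\Ex e^{-|BX|^2/2}\le1-c\min\{|B|^2,1\}.
\end{equation}
Comparing \eqref{global} with \eqref{local}, we also get $|\mathcal P(B)-1+|B|^2/2|\le Ck^8\delta^3$ for $|B|\le\delta$. Let $\mathcal P_0,\mathcal P_1,\mathcal P_2$ be the homogeneous parts of $\mathcal P$. Evaluation at $0$ and at $\pm\delta B/|B|$ gives
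\[
\mathcal P_0=\frac{Z(U)}{Z_k}=1+O(\delta^3),\qquad|\mathcal P_1(B)|\le Ck^8\delta^2|B|,\qquad\mathcal P_2(B)=-\Big(\frac12+o(1)\Big)|B|^2 .
\]
Let $D$ be the $n\times k$ matrix with $UD=0$ and $\tr(BD)=-\mathcal P_1(B)/\mathcal P_0$ for all $B\in\mathcal N_U$. Then $|D|\le Ck^8\delta^2$, so
\begin{equation}\label{Dsmall}
k|D|/\delta=o(1).
\end{equation}
Define $\pi=I-(U^t+D)U$. By Lemma \ref{jacobian}, this is a projection onto $E$, and
\[
\Delta(B):=\Delta_\pi(\ker(U+B))=|\det(I+BD)|\,\frac{Z(U+B)}{Z(U)},\quad B\in\mathcal N_U .
\]
We claim that
\begin{equation}\label{claim}
\Delta(B)\le1-c\min\{|B|^2,1\},\quad\forall\,B\in\mathcal N_U .
\end{equation}

\textbf{Case~1.} $|B|\le\delta$. We have $\det(I+BD)=1+\tr(BD)+O(|B|^2|D|^2)$, and by \eqref{local},
\[
Z(U+B)/Z(U)=1-\tr(BD)-\Big(\frac12+o(1)\Big)|B|^2 .
\]
The linear terms cancel in the product, so $\Delta(B)\le1-|B|^2/4$.

\textbf{Case~2.} $|B|>\delta$ and $\|B\|\le1/\delta$. Let $b=\min\{|B|^2,1\}\ge\delta^2$. By \eqref{global} and \eqref{gain},
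\[
Z(U+B)/Z(U)\le1-cb+O(\delta^3).
\]
Also $|\det(I+BD)|\le e^{|B||D|}$. Since $\delta\le|B|\le\sqrt k/\delta$, \eqref{Dsmall} gives $|B||D|=o(1)\,b$. So \eqref{claim} holds.

\textbf{Case~3.} $\|B\|>1/\delta$. Replacing $(U,B,D)$ by $(OU,OB,DO^t)$ with $O\in{\rm O}(k)$, we may assume that the rows of $B$ are orthogonal, with lengths $\sigma_1,\dots,\sigma_k$. Then $(U+B)X$ has diagonal covariance with entries $1+\sigma_i^2$. By Theorem \ref{known} (2), its density satisfies $p(te_i)\ge(1-Ck|t|/\sigma_i)p(0)$ whenever $\sigma_i>0$. Integrating in $t$ shows that deleting the $i$-th row multiplies $Z$ by at least $\sigma_i/(Ck)$.

Delete in turn all rows with $\sigma_i>1/\delta$, and let $j<k$ be the number of remaining rows. By \eqref{global}, applied to the remaining rows of $U$ and $B$, the final value of $Z$ is at most $2Z_j$. (If $j=0$, it equals $1$.) Hence
\[
\frac{Z(U+B)}{Z(U)}\le3\prod_{\sigma_i>1/\delta}\frac{Ck}{\sigma_i}.
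\]
Weyl's inequality gives $|\det(I+BD)|\le\prod_i(1+\sigma_i|D|)$. So by \eqref{Dsmall},
\[
\Delta(B)\le3\,(1+|D|/\delta)^k\,\big(Ck(\delta+|D|)\big)^{k-j}=o(1).
\]
This completes the proof of \eqref{claim}.

The subspaces $\ker(U+B)$, $B\in\mathcal N_U$, are exactly the $E'\in G(n,m)$ with $E'\cap E^\perp=\{0\}$. Every other $E'$ is a limit of such subspaces with $|B|\to\infty$. Since $\Delta_\pi$ is continuous, \eqref{claim} gives $\Delta_\pi(E')<1$ for all $E'\ne E$.
\end{proof}

\noindent{\bf Remark 2.} By \cite{Va}, there are a body $K_0\subset\mathbb R^4$ and a plane $E_0$ with no area-contracting projection. Let $K=K_0\times[-1,1]^{n-4}$ and $E=E_0\times\mathbb R^{n-4}$. An area-contracting projection onto $E$ would induce one onto $E_0$ on the quotient by $\mathbb R^{n-4}$. So in every dimension $n\ge4$, the conclusion of Theorem \ref{main} fails for some body and some subspace of codimension two.

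\vskip 20pt
\section{\bf Proof of Theorem \ref{two}}\label{s4}
\vskip 10pt

Two subspaces of codimension two in $\Rn$ share a subspace of dimension $n-4$. Integrating along it will reduce the theorem to the following planar inequality, in which $L^\circ$ is the polar body of $L$.

\begin{lem}\label{planar}
Let $K,L$ be origin-symmetric convex bodies in $\mathbb R^2$, let $T:K\to L^\circ$ be measurable, and let
\[
Py=\frac3{\V_2(K)}\int_K\ip{T(x)}y\,x\dd x,\quad y\in\mathbb R^2 .
\]
Then $\V_2(PL)\le\frac98\V_2(K)$.
\end{lem}

\begin{proof}
\textbf{Step~1.} Reduce to $K=[-1,1]^2$.

By approximation from inside, assume that $K$ is a polygon. If it has at least six vertices, we use Mahler's vertex sliding \cite{Ma}. Take consecutive vertices $x_1,x_2,x_3$, and move $\pm x_2$ to $\pm(x_2+t(x_3-x_1))$ by shearing the triangles $\pm\operatorname{conv}\{x_1,x_2,x_3\}$. Transport $T$ by this area-preserving map. Then $P$ changes by $t$ times a matrix of rank at most one, so $\det P$ is affine in $t$.

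The polygon stays convex for $t$ in a compact interval around $0$, and it has fewer vertices at both endpoints. At one of the endpoints, $|\det P|$ has not decreased. Repeating this, we reach a parallelogram. After linear changes of variables, we may assume that $K=[-1,1]^2$ and, unless $P$ is singular, that $P=I$. We must show that $\V_2(L)\le9/2$.

\textbf{Step~2.} Choose a parallelogram inscribed in $L$.

For $u\in\partial L$, let $v\in\partial L$ be the point following $u$ counterclockwise such that the rays through $\pm u,\pm v$ cut $L$ into four parts of equal area. Let $A$ be the linear map with $A(1,-1)=u$ and $A(1,1)=v$. Then $\det A>0$. As $u$ moves to $-u$, the matrix $A$ moves continuously to $-A$, so it is symmetric for some $u$. Replacing $u$ by $-u$ if necessary, we may assume that $A$ is positive definite.

For $s\in[0,1]$, put $\psi_1(s)=\|(1-s)u+sv\|_L$ and $\psi_2(s)=\|(1-s)v-su\|_L$. Computing the areas of the sectors gives
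\[
\int_0^1\psi_1^{-2}\dd s=\int_0^1\psi_2^{-2}\dd s=\rho:=\frac{\V_2(L)}{4\det A}\ge1 .
\]
We claim that $\rho\le2$. In the coordinates in which $u=e_1$ and $v=e_2$, each quadrant of $L$ has area $\rho/2$. The supporting lines at $u$ and $v$ show that $L\subset\{|x+\alpha y|\le1,\ |\beta x+y|\le1\}$ for some $\alpha,\beta$. If $\alpha\beta\le0$, this parallelogram has area at most $4$. If $\alpha\beta>0$, one quadrant of $L$ lies in a unit square. In both cases $\rho\le2$.

\textbf{Step~3.} Estimate the trace of $A$.

Write $\int_0^1\psi_i\dd s=(1+b_i)/2$, so that $b_i\le1$. If $0<b_i<1$, apply Theorem \ref{ballfavard} (2) to the concave function $1-\psi_i$, with $\Phi(s)=(1-s)^{-2}$. This gives $b_i\le1/\rho$, which is also clear when $b_i\le0$ or $b_i=1$. Since $P=I$,
\[
\tr A=\frac34\int_K\ip{T(x)}{Ax}\dd x\le\frac34\int_K\|Ax\|_L\dd x=\int_0^1(\psi_1+\psi_2)\dd s\le1+\frac1\rho .
\]
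Therefore $\V_2(L)=4\rho\det A\le\rho(\tr A)^2\le(1+\rho)^2/\rho\le9/2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{two}\thinspace\rm:]
As in \cite{LLX}, we regularize by a Gaussian. Let $f_\varepsilon$ be the convolution of $\mathbf 1_K$ with the density of $\varepsilon G$. It is a positive, even, log-concave Schwartz function. Define
\[
\pi_\varepsilon y=-\Big(\int_Ef_\varepsilon\Big)^{-1}\int_E\ip{\nabla f_\varepsilon(x)}y\,x\dd x,\quad y\in\Rn .
\]
Integration by parts shows that $\pi_\varepsilon$ is a projection onto $E$. Let $J_\varepsilon(E')$ be its Euclidean Jacobian on $E'\in G(n,m)$. We claim that
\begin{equation}\label{eps}
J_\varepsilon(E')\int_{E'}f_\varepsilon\le\frac98\int_Ef_\varepsilon .
\end{equation}

Since $m\in\{2,n-2\}$, there is a subspace $H\subset E\cap E'$ of dimension $m-2$. Put
\[
g(x)=\int_Hf_\varepsilon(x+y)\dd y\enspace(x\in H^\perp),\qquad E_0=E\cap H^\perp,\qquad E_0'=E'\cap H^\perp .
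\]
Let $Q\subset H^\perp$ be the unit ball of the norm associated with $g$ by Theorem \ref{ballfavard} (1), and let $\xi=\nabla\|\cdot\|_Q$, which takes values in $Q^\circ$. Polar coordinates give $\V_2(Q\cap E_0)=\int_Ef_\varepsilon$ and $\V_2(Q\cap E_0')=\int_{E'}f_\varepsilon$. Differentiating the definition of the norm gives
\[
\int_0^\infty\nabla g(rx)\,r^2\dd r=-\|x\|_Q^{-3}\,\xi(x),\quad x\ne0 .
\]
Hence, for $y\in E_0'$, the component of $\pi_\varepsilon y$ in $E_0$ is
\[
-\Big(\int_{E_0}g\Big)^{-1}\int_{E_0}\ip{\nabla g(x)}y\,x\dd x=\frac3{\V_2(Q\cap E_0)}\int_{Q\cap E_0}\ip{\xi(x)}y\,x\dd x .
\]
As $\pi_\varepsilon$ is the identity on $H$, this map from $E_0'$ to $E_0$ has Jacobian $J_\varepsilon(E')$. Lemma \ref{planar}, applied to $Q\cap E_0$ and $Q\cap E_0'$, now gives \eqref{eps}.

For small $\varepsilon$, the integrals in \eqref{eps} are bounded above and below uniformly in $E'$, so the Jacobians $J_\varepsilon(E')$ are uniformly bounded. Taking $E'$ spanned by a hyperplane of $E$ and a vector in $E^\perp$, we see that the maps $\pi_\varepsilon$ are bounded. Let $\pi$ be a limit point as $\varepsilon\to0^+$. Since $\int_{E'}f_\varepsilon\to\V_m(K\cap E')$ for every $E'$, \eqref{eps} yields $\Delta_\pi\le9/8$. The last assertion of the theorem follows from \eqref{compare}.
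\end{proof}

\noindent{\bf Remark 3.} Equality holds in Lemma \ref{planar} for $K=L^\circ=[-1,1]^2$ and $T(x)=(\operatorname{sgn}x_1,\operatorname{sgn}x_2)$. By Remark 2, the constant in Theorem \ref{two} cannot be replaced by $1$. We do not know its best value.

\end{document}
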